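\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\mot}{\mathfrak h}
\newcommand{\til}[1]{\widetilde{#1}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{The Tate conjecture for cyclic multiple planes}
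\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Tate conjecture, over finitely generated fields of any
characteristic, for all tame cyclic covers $z^m=f(x,y)$ in which $f$ has
degree at most four. In odd characteristic we also prove it for the
corresponding Artin--Schreier covers. These surfaces have unbounded
geometric genus. The argument applies as well to cyclic quintic and sextic
surfaces, and it yields the conjecture of Birch and Swinnerton-Dyer in
towers of function fields for several large families of Jacobians. In each
case, divisors on the surface are obtained from an auxiliary uniruled
threefold.
\end{abstract}

\maketitle

\section{Introduction}

There are few known ways of producing a divisor from a Galois-invariant
cohomology class. The oldest concerns a product of two curves $B\times C$.
Apart from the two fibers, a divisor class on $B\times C$ is a homomorphism
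between the Jacobians, so the Tate conjecture for $B\times C$ follows from
the theorems of Tate, Zarhin and Faltings on homomorphisms of abelian
varieties. The conjecture then holds for every surface which is dominated
by such a product. This accounts for Fermat surfaces \cite{SK}, Delsarte
surfaces \cite{Shioda}, Berger's surfaces $z^m=a(x)/b(y)$ \cite{Berger},
and their Artin--Schreier analogues \cite{PU}. It also underlies Ulmer's
elliptic curves and Jacobians of large rank over function fields
\cite{Ulmer02,Ulmer07}. In all of these examples, the equation has few
monomials or its variables separate.

A second source of divisors is the Kuga--Satake construction. It proves the
Tate conjecture for K3 surfaces \cite{Andre,MP} and for many other surfaces
of geometric genus one (see \cite{Moonen}, and the work of Hamacher, Yang
and Zhao in positive characteristic). It places no restriction on the shape
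of an equation, but it needs a Hodge structure with $h^{2,0}=1$.

Now consider the cyclic multiple plane $z^m=f(x,y)$, where $f$ is a general
quartic. For $m=4$ this is a K3 surface, whose periods were used by
Kond\=o \cite{Kondo} to uniformize the moduli of plane quartics by a ball.
The geometric genus grows linearly with $m$, and equals $m-3$ when $4$
divides $m$. For large $m$ the second method is therefore unavailable, and
we know of no product of curves which dominates the surface. Our purpose is
to prove the Tate conjecture for these surfaces and their relatives. The
following statement combines Propositions \ref{prop:quartic} and
\ref{prop:sextic}.

\begin{theorem*}
Let $k$ be a finitely generated field of characteristic $p\ge0$, let
$f\in k[x,y]$ have degree $d\ge1$, and let $m\ge2$ be invertible in $k$.
The Tate conjecture holds for every smooth projective surface which is
birational to a component of $z^m=f(x,y)$, in each of the following cases:
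\begin{enumerate}
\item $d\le4$, and $m$ is arbitrary;
\item $d=5$, and $m\in\{2,3,4,5,6,8,10\}$;
\item $d=6$, and $m\in\{2,3,4,6\}$.
\end{enumerate}
If $d\le4$ and $p$ is odd, the same is true of $A(z)=f(x,y)$ for every
separable additive polynomial $A$.
\end{theorem*}

No assumption is made on the singularities of $f$. Cases (b) and (c)
include all smooth surfaces $z^d=f(x_0,x_1,x_2)$ in $\PP^3$ of degree five
or six. Case (a) is an instance of a general criterion, Theorem
\ref{thm:criterion}: if $g$ is a rational function on a surface, and the
generic double cover $t\,u(1-u)=g$ is uniruled, then all the covers $z^m=g$
satisfy the Tate conjecture. If the double cover is unirational, their Chow
motives are of abelian type. As a consequence, the conjecture of Birch and
Swinnerton-Dyer holds throughout the Kummer tower over $\Fq(t)$ for an
$11$-parameter family of curves of genus three, a $13$-parameter family of
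curves of genus four, and a $5$-parameter family of elliptic curves.

The proof replaces a surface $X$, with its covering group $G$, by a
threefold $(X\times C)/G$, where $C$ is a fixed curve with complex
multiplication. This construction is not new. It goes back to the inductive
structure of Fermat varieties found by Shioda and Katsura \cite{SK}, and
its effect on Hodge structures is van Geemen's half twist \cite{vG}. The
closest earlier work is that of van Geemen and Izadi \cite{vGI}. They study
half twists for complex cyclic hypersurfaces, among them the cases
$m=d=4,5,6$ above, and realize them in the cohomology of hypersurfaces of
one more dimension. Our contribution is to choose $C$ so that the threefold
is uniruled in every characteristic and, in case (a), for all $m$ at once.
There it is simply a family of (possibly singular) del Pezzo surfaces of
degree two. The decomposition of the diagonal of Bloch and Srinivas
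\cite{BS} then turns Tate classes on $X$ into homomorphisms of abelian
varieties. The list of pairs $(d,m)$ in the theorem is as long as this
method allows; see Remark \ref{rem:sharp}.

\section{Notation on cycles}

\subsection{Tate classes}

Throughout, $k$ is a field which is finitely generated over its prime
field, $p\ge0$ is its characteristic, and $F$ is an algebraic closure.
Varieties are taken over $F$ unless we say otherwise. We fix a prime
$\ell\ne p$, and write $H^i(V)$ for \'etale cohomology with coefficients in
$\Q_\ell$. Chow groups and Chow motives have rational coefficients, and
correspondences act from the first factor to the second.

A smooth projective variety $V$ has a model over a finite extension of $k$.
A class in $H^{2i}(V)(i)$ is a \emph{Tate class} if it is fixed by an open
subgroup of the Galois group, and is \emph{algebraic} if it is a
$\Q_\ell$-linear combination of cycle classes. Correspondences preserve
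both properties. We say that a smooth projective surface $X$
\emph{satisfies the Tate conjecture} if every Tate class in $H^2(X)(1)$ is
algebraic. By taking norms of divisors one recovers the usual formulation:
for any model $X_0$ over a finite extension of $k$, the Galois invariants
in $H^2(X)(1)$ are spanned by $\Pic(X_0)$.

We use the theorem on homomorphisms of abelian varieties in the following
form. It is due to Tate \cite{Tate66} over finite fields, to Zarhin and
Mori in positive characteristic \cite{Zarhin,MB}, and to Faltings
\cite{FW} in characteristic zero.

\begin{theorem}\label{thm:hom}
If $V$ and $V'$ are smooth and projective, then every Tate class in the
summand $H^1(V)\otimes H^1(V')(1)$ of $H^2(V\times V')(1)$ is algebraic.
\end{theorem}

If $X\dashrightarrow X'$ is a dominant rational map of smooth projective
surfaces and $X$ satisfies the Tate conjecture, then so does $X'$
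\cite[\S5]{Tate94}. In particular the conjecture is birationally invariant,
and we say that a singular or open surface satisfies it if a smooth
projective model does.

\begin{lemma}\label{lem:quotient}
Let a finite group $N$ act faithfully on a smooth projective surface $X$.
If $X/N$ satisfies the Tate conjecture, then every $N$-invariant Tate class
$x\in H^2(X)(1)$ is algebraic.
\end{lemma}

\begin{proof}
Let $X'$ be a smooth projective model of $X/N$. Blow up points of $X$ to
obtain a morphism $\pi:\til X\to X'$, and let $\til x$ be the pullback of
$x$. The Tate class $\pi_*\til x$ is algebraic. Over a dense open subset
$U\subset X'$, the map $\pi$ is an \'etale Galois cover with group $N$, and
so $|N|\,\til x-\pi^*\pi_*\til x$ vanishes on $\pi^{-1}(U)$. This
difference is therefore a combination of the classes of the curves outside
$\pi^{-1}(U)$. Hence $\til x$ is algebraic, and so is its pushforward $x$.
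\end{proof}

\subsection{Uniruled varieties}

A projective variety is \emph{uniruled} if a rational curve passes through
its geometric generic point. No separability is required. This is a
birational property, it is insensitive to extension of the algebraically
closed ground field, and it passes to the image of a generically finite
dominant map. We call a reducible scheme uniruled (or unirational) if each
of its reduced components is. A uniruled surface is dominated by a surface
$B\times\PP^1$, and thus satisfies the Tate conjecture.

The next two lemmas are standard. We include proofs because we need them
for arbitrarily singular fibers.

\begin{lemma}\label{lem:specialize}
Let $\mathcal W\to T$ be flat and projective, with $T$ integral and
Noetherian. If the geometric generic fiber is uniruled, then so is every
geometric fiber.
\end{lemma}

\begin{proof}
Let $x$ be a generic point of a fiber. By flatness, $x$ is a specialization
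of a generic point $y$ of the generic fiber. Choose a discrete valuation
ring $R$ and a map $\Spec R\to\mathcal W$ which takes the generic and
closed points to $y$ and $x$. This gives a section of $\mathcal W_R$. After
a finite extension of the fraction field, a rational curve in the generic
fiber passes through the section. The closure of this curve contains the
section, and its geometric special fiber is a union of rational curves
\cite[\S II.2]{Kollar}. One of them passes through the given point above
$x$.
\end{proof}

\begin{lemma}\label{lem:weighted}
Let $w_0,\dots,w_r$ be positive integers which divide $e$, and suppose that
$r\ge3$ and $\sum w_i>e$. Then every hypersurface of degree $e$ in
$\PP(w_0,\dots,w_r)$, over any algebraically closed field, is uniruled.
\end{lemma}

\begin{proof}
The sheaf $\mathcal O(e)$ is invertible, so the universal hypersurface is
flat over the projective space, over $\Z$, of its coefficients. By Lemma
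\ref{lem:specialize} it is enough to treat the geometric generic fiber $W$,
which has characteristic zero. It is quasi-smooth, because the Fermat
hypersurface is. So $W$ is normal, and adjunction gives
$K_W+\Delta\sim_\Q\mathcal O(e-\sum w_i)$, where the effective
$\Q$-divisor $\Delta$ accounts for stabilizers in codimension one. A
general complete intersection curve in $W$ lies in the smooth locus and has
negative intersection with $K_W$. By the criterion of Miyaoka and Mori
\cite{MM}, $W$ is uniruled.
\end{proof}

\section{Twisting a surface by a curve}

\subsection{Decomposition of the averaging projector}

When a finite group $G$ acts on a smooth projective variety $Y$, we view
elements of $\Q[G]$ as correspondences on $Y$. The projector
$e_G=|G|^{-1}\sum_{\sigma\in G}\sigma$ is equal to its transpose. The
following is the argument of \cite{BS}, applied to a quotient.

\begin{lemma}\label{lem:diagonal}
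Suppose that $W=Y/G$ is uniruled.
\begin{enumerate}
\item There are divisors $D,Z\subset Y$ and a decomposition
$e_G=\Gamma_1+\Gamma_2$ in the Chow group of $Y\times Y$, with $\Gamma_1$
supported on $D\times Y$ and $\Gamma_2$ supported on $Y\times Z$.
\item Suppose that $W$ is a threefold with a dominant rational map to a
curve whose geometric generic fiber is unirational. Then we may take $Z$ to
have dimension one.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be an algebraic closure of $F(Y)$, let $\eta\in Y(\Omega)$ be
the tautological point, and let $\bar\eta$ be its image in $W(\Omega)$. We
first find a closed subset $\bar Z\subset W$, defined over $F$, such that
$\bar\eta$ is rationally equivalent to a point of $\bar Z_\Omega$.

For (a), take an ample divisor; it meets any rational curve through
$\bar\eta$. For (b), let $W'$ be the closure of the graph of the rational
map, and choose a curve in $W'$ which dominates the base. It meets every
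component of the geometric generic fiber, since these components are
conjugate. Each component is the image of a smooth projective rational
surface, so any two of its $\Omega$-points are rationally equivalent. We
take $\bar Z$ to be the image of this curve in $W$.

Let $Z$ be the inverse image of $\bar Z$ in $Y$. Pushforward identifies
$\CH_0(Y_\Omega)^G$ with $\CH_0(W_\Omega)$ \cite[Ex.~1.7.6]{Fulton}, so
$e_G(\eta)$ vanishes in $\CH_0((Y\smallsetminus Z)_\Omega)$. Since we use
rational coefficients, it already vanishes over $F(Y)$. Thus the
correspondence $e_G$ vanishes on
$(Y\smallsetminus D)\times(Y\smallsetminus Z)$ for some divisor $D$, and
the localization sequence gives the decomposition.
\end{proof}

\subsection{Tate classes on the surface}

For the rest of this section, $G$ is a finite abelian group which acts
faithfully on a smooth projective surface $X$, and which also acts on a
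smooth projective curve $C$. It acts diagonally on $Y=X\times C$. Call a
character of $G$ \emph{missing} if it does not occur in
$H^1(C)\otimes\overline\Q_\ell$. Set
\[
\theta=\frac1{|G|}\sum_{\sigma\in G}\tr\bigl(\sigma\mid H^1(C)\bigr)\,\sigma .
\]
The traces are integers, so $\theta\in\Q[G]$. The value of a character
$\psi$ on $\theta$ is the multiplicity of $\psi^{-1}$ in $H^1(C)$, which
equals that of $\psi$. So either $\psi(\theta)\ne0$, or $\psi$ is missing;
and $\psi(e_{\ker\psi})=1$ in any case. Because $\Q[G]$ is a product of
fields, there is an identity
\begin{equation}\label{eq:unit}
1=a\,\theta+\sum_{\psi\text{ missing}}b_\psi\,e_{\ker\psi},
\qquad a,b_\psi\in\Q[G].
\end{equation}

We can recover $\theta$ from the projector $e_G$ on $Y$. Choose a point
$o\in C$, and let $\delta=\Delta_C-o\times C-C\times o$. Its class lies in
$H^1(C)\otimes H^1(C)(1)$. Let $\alpha$ be the correspondence from $X$ to
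$Y\times C=X\times C\times C$ given by exterior product with $\delta$. Let
$\beta$ be the correspondence in the other direction which restricts to
$X\times\Delta_C$ and then pushes forward to $X$. By the Lefschetz formula,
$(\sigma\times1)^*\delta$ has degree $-\tr(\sigma\mid H^1(C))$ on
$\Delta_C$. Therefore, in $\CH^2(X\times X)$,
\begin{equation}\label{eq:theta}
\beta\circ(e_G\otimes1)\circ\alpha=-\theta .
\end{equation}

\begin{proposition}\label{prop:twist}
Suppose that $(X\times C)/G$ is uniruled, and that $X/\ker\psi$ satisfies
the Tate conjecture for each missing character $\psi$. Then $X$ satisfies
the Tate conjecture.
\end{proposition}

\begin{proof}
Let $x\in H^2(X)(1)$ be a Tate class. By \eqref{eq:unit} and Lemma
\ref{lem:quotient}, it suffices to show that $\theta x$ is algebraic. Put
\[
\xi=\alpha(x)=x\otimes\delta\ \in\ H^3(Y)\otimes H^1(C)(2).
\]
This is a Tate class. By \eqref{eq:theta}, it suffices to show that
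$(e_G\otimes1)\xi$ is algebraic.

Apply Lemma \ref{lem:diagonal}(a), and let $i:\til D\to Y$ and
$j:\til Z\to Y$ be resolutions of the (possibly reducible) surfaces $D$ and
$Z$. The cycles $\Gamma_1$ and $\Gamma_2$ lift to cycles $\gamma_1$ on
$\til D\times Y$ and $\gamma_2$ on $Y\times\til Z$, so that
\begin{equation}\label{eq:factor}
e_G=\gamma_1\circ i^*+j_*\circ\gamma_2 .
\end{equation}
The Tate class $(\gamma_2\otimes1)\xi$ lies in
$H^1(\til Z)\otimes H^1(C)(1)$, and is algebraic by Theorem \ref{thm:hom}.
The Tate class $(i^*\otimes1)\xi$ lies in $H^3(\til D)\otimes H^1(C)(2)$.
By hard Lefschetz, cup product with an ample class is a Galois-equivariant
isomorphism $H^1(\til D)\to H^3(\til D)(1)$. So $(i^*\otimes1)\xi$ is the
product of a divisor class and a Tate class in
$H^1(\til D)\otimes H^1(C)(1)$, and it too is algebraic. Now
\eqref{eq:factor} shows that $(e_G\otimes1)\xi$ is algebraic.
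\end{proof}

\subsection{Chow motives}

A slightly stronger hypothesis determines the type of the Chow motive
$\mot(X)$. For the factorization of $e_G$ below, compare the theorem of
Gorchinskiy and Guletski\u\i\ on threefolds with representable zero-cycles
\cite{GG}.

\begin{proposition}\label{prop:motive}
Suppose that $(X\times C)/G$ satisfies the hypothesis of Lemma
\ref{lem:diagonal}(b), and that $X/\ker\psi$ is uniruled for each missing
character $\psi$. Then there is a smooth projective curve $B$, possibly
disconnected, such that $\mot(X)$ is a direct summand of a finite sum of
Tate twists of $\mot(B\times C)$. In particular, $\mot(X)$ is of abelian
type, and is finite-dimensional in the sense of Kimura \cite{Kimura}.
\end{proposition}

\begin{proof}
Say that a correspondence \emph{factors through curves} if it factors
through a finite sum of Tate twists of motives of curves. We claim that the
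projector $e_G$ on $Y$ has this property. Write it as in
\eqref{eq:factor}, where now $\til Z$ is a curve, and expand
$e_G=e_G\circ{}^te_G$. Three of the four terms factor through $\til Z$. The
fourth is
\[
\gamma_1\circ(i^*\circ i_*)\circ{}^t\gamma_1 .
\]
Here $i^*\circ i_*$ has codimension three in the fourfold
$\til D\times\til D$. It is thus a combination of curves, and the
correspondence defined by a curve factors through the normalization of that
curve. This proves the claim.

By \eqref{eq:theta}, $\theta$ factors through a sum of Tate twists of
$\mot(B\times C)$ for some curve $B$. If $\psi$ is missing, then Lemma
\ref{lem:diagonal}(a), applied to the action of $\ker\psi$ on the surface
$X$, shows that $e_{\ker\psi}$ factors through curves. The motive of a
curve is a summand of the motive of its product with $C$. After enlarging
$B$, we conclude from \eqref{eq:unit} that the identity of $\mot(X)$
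factors as required.
\end{proof}

\section{Kummer and Artin--Schreier covers}

Let $S$ be a smooth projective surface, and let $g\in F(S)$ be nonconstant.
A \emph{Kummer cover} of $(S,g)$ is a surface $X$ with function field
$F(S)(z)$, where $z^m=g$ and $m$ is invertible in $F$. An
\emph{Artin--Schreier cover} is defined in the same way by an equation
$A(z)=g$, where $A\in F[z]$ is a separable additive polynomial. Whenever we
speak of Artin--Schreier covers, \emph{we assume that $p$ is odd}.

The equation need not be irreducible, so the Galois group $G$ of
$F(X)/F(S)$ is a subgroup of $\mu_m$ or of $\ker A$. We take $X$ to be the
minimal resolution of the normalization of $S$ in $F(X)$, so that $G$ acts
on $X$.

\subsection{The auxiliary curves}

For $a\in\{1,2\}$, let $C_{m,a}$ be the smooth projective model of
$w^m=u^a(1-u)$, with $\mu_m$ acting on $w$ by multiplication. Let $C_A$ be
the smooth projective model of $A(w)=u^2$, with $\ker A$ acting on $w$ by
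translation.

\begin{lemma}\label{lem:curves}
\begin{enumerate}
\item A character $\chi$ of $\mu_m$ occurs in $H^1(C_{m,a})$ if
$\chi^a\ne1$ and $\chi^{a+1}\ne1$.
\item Every nontrivial character of $\ker A$ occurs in $H^1(C_A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), $\chi$ defines a tame local system of rank one on
$\PP^1\smallsetminus\{0,1,\infty\}$ which is ramified at all three points.
Its Euler characteristic is $-1$, so $\chi$ has multiplicity one.

In (b), let $N$ be the kernel of the character; it has index $p$. Factor
$A=A'\circ A_N$, where $A_N$ is the separable additive polynomial with
kernel $N$. Then $C_A/N$ is the curve $A'(w')=u^2$, of genus $(p-1)/2$, and
its quotient by $\Z/p$ is rational. So $H^1(C_A/N)$ is a nonzero
representation of $\Z/p$ with rational traces and no invariants. It
therefore contains every nontrivial character.
\end{proof}

\begin{lemma}\label{lem:threefold}
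\begin{enumerate}
\item Let $X$ be a Kummer cover, and let $C=C_{m,a}$. Then $(X\times C)/G$
is birational to a component of
\[
v^m\,u^a(1-u)=g .
\]
If $\psi$ is missing, then $X/\ker\psi$ is birational to a component of
$z^r=g$ for some divisor $r$ of $m$ with $r\le a+1$.
\item Let $X$ be an Artin--Schreier cover, and let $C=C_A$. Then
$(X\times C)/G$ is birational to a component of
\[
u^2=g-A(v),
\]
and only the trivial character can be missing.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $v=z/w$ in (a), and $v=z-w$ in (b). The displayed equation holds, and
$G$ fixes the field $L=F(S)(u,v)$. Moreover $F(X\times C)=L(z)$, and $z$
has degree at most $|G|$ over $L$. Hence $L$ is the fixed field of $G$.

Let $\psi$ be missing, and extend it to a character $\chi$ of $\mu_m$ or of
$\ker A$. Then $\chi$ does not occur in $H^1(C)$. In (b), this forces
$\chi=1$. In (a), the order $r$ of $\chi$ divides $a$ or $a+1$. The group
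$\ker\psi=G\cap\mu_{m/r}$ is the stabilizer of $z^{m/r}$, which is an
$r$-th root of $g$.
\end{proof}

\subsection{Suspensions}

When $a=1$, the threefolds of Lemma \ref{lem:threefold} are all obtained by
base change from a single family of surfaces. This is why one geometric
hypothesis controls a whole tower of covers.

\begin{definition}
The \emph{suspension} of $(S,g)$ is the surface $S_t$, over an algebraic
closure of $F(t)$, which is defined as a double cover of $S$ by
\[
t\,u(1-u)=g .
\]
\end{definition}

Only its birational class will matter. If $p\ne2$, the substitution
$U=\sqrt{-t}\,(u-\tfrac12)$ puts it in the form
\begin{equation}\label{eq:square}
U^2=g-t/4 .
\end{equation}

\begin{theorem}\label{thm:criterion}
Let $X$ be a Kummer or Artin--Schreier cover of $(S,g)$.
\begin{enumerate}
\item If $S_t$ is uniruled, then $X$ satisfies the Tate conjecture.
\item If $S_t$ is unirational, then $\mot(X)$ is of abelian type.
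\end{enumerate}
\end{theorem}

\begin{proof}
Take $C=C_{m,1}$ or $C=C_A$, and let $W=(X\times C)/G$. The function $v$ of
Lemma \ref{lem:threefold} is nonconstant on $W$. Each component of its
geometric generic fiber is birational to a component of $S_t$, where
$t=v^m$ in the Kummer case and, by \eqref{eq:square}, $t=4A(v)$ in the
Artin--Schreier case. So $W$ is uniruled, and in (b) it satisfies the
hypothesis of Lemma \ref{lem:diagonal}(b).

By Propositions \ref{prop:twist} and \ref{prop:motive}, it remains to show
that $X/\ker\psi$ is uniruled when $\psi$ is missing. By Lemma
\ref{lem:threefold}, there are two possibilities. The first is $S$ itself,
which is uniruled because it is dominated by $S_t$. The second, which
arises only for $p\ne2$, is a component of $z^2=g$. The closure of
\eqref{eq:square} in $S\times\PP^1\times\Aff^1_t$ is flat and projective
over the $t$-line, and the surface in question is birational to a component
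of its fiber at $t=0$. It is uniruled by Lemma \ref{lem:specialize}.
\end{proof}

\begin{remark}
On cohomology, passing from the curves $g=t$ to the surfaces
\eqref{eq:square} is convolution with the quadratic character, in the sense
of Katz \cite{Katz}. Such a convolution multiplies the Mellin transform by
a Jacobi sum and the Fourier transform by a Gauss sum. The curves $C_{m,1}$
and $C_A$ are the geometric origin of these factors.
\end{remark}

\section{From del Pezzo surfaces to cyclic covers}

We now apply these results to explicit families. Over a finite field, the
Tate conjecture for a fibered surface is a statement about the Jacobian of
the generic fiber, and we begin by recalling this.

\subsection{Jacobians over function fields}

We say that an abelian variety over $\Fq(z)$ \emph{satisfies BSD} if its
rank equals its analytic rank, its Tate--Shafarevich group is finite, and
the leading coefficient of its $L$-function is given by the formula of
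Birch and Swinnerton-Dyer.

\begin{definition}
Let $\mathcal C$ be a smooth, projective, geometrically connected curve
over $\Fq(s)$. We say that \emph{BSD holds in towers} for $\mathcal C$ if
its Jacobian satisfies BSD over $\Fq(z)$ whenever
\begin{enumerate}
\item $s=z^m$, with $m$ prime to $p$; or
\item $p$ is odd and $s=A(z)$, with $A\in\Fq[z]$ separable and additive.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:bsd}
Let $S\to\PP^1_s$ be a smooth projective model of $\mathcal C$, viewed over
$\overline{\mathbb F}_q$. If the suspension of $(S,s)$ is uniruled, then
BSD holds in towers for $\mathcal C$.
\end{lemma}

\begin{proof}
A smooth projective model of $\mathcal C\otimes\Fq(z)$ is, up to birational
equivalence, a Kummer or Artin--Schreier cover of $(S,s)$. It satisfies the
Tate conjecture by Theorem \ref{thm:criterion}. For a surface over $\Fq$
which is fibered over a curve, with smooth and geometrically connected
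generic fiber, the Tate conjecture is equivalent to the equality of rank
and analytic rank for the Jacobian of that fiber, and this equality implies
the rest of BSD. See \cite{TateBSD,KT}, and \cite{Ulmer14} for a
consolidated account.
\end{proof}

\subsection{Plane quartics}

Let $f$ and $h$ be ternary forms of degrees four and two, with $g=f/h^2$
nonconstant. Taking $h=x_0^2$ gives all polynomials of degree at most four
on $\Aff^2$. Up to scalars and projective equivalence, the pairs $(f,h)$
depend on $14+5-8=11$ parameters.

\begin{proposition}\label{prop:quartic}
\begin{enumerate}
\item Every Kummer or Artin--Schreier cover of $(\PP^2,f/h^2)$ satisfies
the Tate conjecture.
\item If $p\ne2$ and the curve $f=0$ is smooth, the Chow motives of these
covers are of abelian type.
\item If $f$ and $h$ are defined over $\Fq$ and $f=0$ is smooth, then BSD
holds in towers for the genus three curve $f=sh^2$.
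\end{enumerate}
\end{proposition}

\begin{proof}
With $U=hu$, the suspension becomes the hypersurface
\[
t\,U(h-U)=f
\]
of degree four in $\PP(1,1,1,2)$. It is uniruled by Lemma
\ref{lem:weighted}. Under the hypotheses of (b), it is the double plane
branched along the smooth quartic $f-th^2/4=0$. This is a del Pezzo surface
of degree two, and hence rational. Apply Theorem \ref{thm:criterion} and
Lemma \ref{lem:bsd}.
\end{proof}

The divisors produced in this way account for arbitrarily large ranks.

\begin{proposition}
Let $q$ be odd. Let $f\in\Fq[x,y]$ be a quartic whose homogeneous part of
degree four is squarefree, and which has nine distinct nonzero critical
values. Let $J$ be the Jacobian of the curve $f(x,y)=s$. There is a
constant $c$ such that, for all large $n$ and for $s=z^{q^n+1}$,
\[
\rank J(\Fq(z))\ \ge\ \frac{q^n+1}{2n}-c .
\]
\end{proposition}

\begin{proof}
Ulmer \cite[Thm.~4.7]{Ulmer07} proves this inequality for the analytic rank
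of a symplectically self-dual Galois representation over $\Fq(s)$, provided
that the following sum is odd: the degree of the conductor away from $0$
and $\infty$, plus the Swan conductors at $0$ and $\infty$. We check this
for $H^1(J)$.

Every projective quartic $f=s$ is smooth along the line at infinity. The
cubics $f_x$ and $f_y$ have no common zero at infinity, so by B\'ezout's
theorem the nine critical points are nondegenerate and there are no others.
Over each critical value, the fiber therefore has a single node and is
irreducible, and the conductor exponent is one. At all other finite places,
including $s=0$, the curve has good reduction. Near $\infty$, put
$s=\tau^{-4}$ and $(x,y)=(x',y')/\tau$. The equation then reduces modulo
$\tau$ to the smooth quartic $f_4(x',y')=1$, where $f_4$ is the part of
degree four. So the ramification at $\infty$ is tame, and the sum is $9$.
Finally, the rank equals the analytic rank by Proposition
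\ref{prop:quartic}(c).
\end{proof}

\subsection{Curves of genus four}

Let $f$ and $h$ be forms of degrees six and three on the quadric cone
$\PP(1,1,2)$, with $f/h^2$ nonconstant, and let $S$ be the resolution of
the cone. Up to scalars and automorphisms, such pairs depend on
$15+5-7=13$ parameters.

\begin{proposition}
Every Kummer or Artin--Schreier cover of $(S,f/h^2)$ satisfies the Tate
conjecture. Suppose further that $f=0$ is a smooth curve which avoids the
vertex. If $p\ne2$, the Chow motives of these covers are of abelian type.
If $f$ and $h$ are defined over $\Fq$, then BSD holds in towers for the
genus four curve $f=sh^2$.
\end{proposition}

\begin{proof}
The suspension is the hypersurface $t\,U(h-U)=f$ of degree six in
$\PP(1,1,2,3)$, which is uniruled by Lemma \ref{lem:weighted}. If $p\ne2$
and $f=0$ is smooth and avoids the vertex, then the same is true of
$f-th^2/4=0$, and the suspension is a smooth del Pezzo surface of degree
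one. We conclude as in Proposition \ref{prop:quartic}.
\end{proof}

\subsection{Elliptic curves}

\begin{proposition}\label{prop:elliptic}
BSD holds in towers for every elliptic curve
\[
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6
\]
over $\Fq(s)$ whose coefficients are polynomials with $\deg a_i\le i/2$.
\end{proposition}

\begin{proof}
The suspension is obtained by substituting $s=t\,u(1-u)$. After this
substitution $a_i$ has degree at most $i$ in $u$, so the suspension is an
affine chart of a hypersurface of degree six in $\PP(1,1,2,3)$. Apply
Lemmas \ref{lem:weighted} and \ref{lem:bsd}.
\end{proof}

\begin{remark}
This family has five parameters. It contains the Legendre curve and Ulmer's
curve $y^2+xy=x^3-s$ \cite{Ulmer02}, for which the Kummer case is known.
For its general member there is also a more elementary proof. If $p\ne2$,
the equation can be written as $y^2=c(x,s)$, with $c$ of total degree
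three. When the plane cubic $c=0$ is smooth, the inverse image of a general
tangent line in the Kummer cover is birational to a curve
$y'^2=\lambda(z^m-b)$. These curves form an isotrivial family, so the cover
is dominated by a product of curves. We know no analogue of this argument
for the general members of the two preceding families.
\end{remark}

\subsection{A conic and a cubic}

Let $b$ and $c$ be ternary forms of degrees two and three, with
$g=c^2/b^3$ nonconstant. For covers branched along this pair of curves, we
use $C_{m,2}$ in place of $C_{m,1}$.

\begin{proposition}
Every Kummer cover of $(\PP^2,c^2/b^3)$ satisfies the Tate conjecture.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:threefold}(a), the threefold $(X\times C_{m,2})/G$ is
birationally fibered in the surfaces $t\,u^2(1-u)=c^2/b^3$, with $t=v^m$.
Substituting $u=c/(b\xi)$, where $\xi$ has degree one, gives the cubic
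surface $\xi^3=t(b\xi-c)$. So the threefold is uniruled. For a missing
character $\psi$, the surface $X/\ker\psi$ is birational to a component of
$z^r=c^2/b^3$ with $r\le3$. For $r=1$ this is the plane. For $r=2$ and
$r=3$, the substitution $z=c/(b\xi)$ gives the quadric $\xi^2=b$ and the
cubic $\xi^3=c$. All of these are uniruled, and Proposition
\ref{prop:twist} applies.
\end{proof}

\subsection{Quintics and sextics}

When $f$ has degree five or six, the suspension of $(\PP^2,f)$ is in
general a K3 surface. For small $m$, the auxiliary threefold is
nevertheless uniruled.

\begin{proposition}\label{prop:sextic}
Let $f\in F[x,y]$ have degree $d\in\{5,6\}$. Let $m$ be invertible in $F$,
and suppose that $m$ divides $2n$, where $n\le5$ if $d=5$ and $n\le3$ if
$d=6$. Then every component of $z^m=f(x,y)$ satisfies the Tate conjecture.
\end{proposition}

\begin{proof}
Take $C=C_{m,1}$. The threefold $v^mu(1-u)=f$ is the image of
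$v^{2n}u(1-u)=f$ under the finite map $v\mapsto v^{2n/m}$. With $U=v^nu$,
the latter becomes
\[
U(v^n-U)=f(x,y).
\]
Give $x,y,v,U$ the weights $2n,2n,d,nd$, and homogenize with a variable of
weight one. We obtain a hypersurface of degree $2nd$ in
$\PP(1,2n,2n,d,nd)$. The hypothesis on $n$ says that $4n+d\ge nd$, so the
sum of the weights exceeds the degree. By Lemmas \ref{lem:weighted} and
\ref{lem:threefold}, $(X\times C)/G$ is uniruled.

For a missing character $\psi$, the surface $X/\ker\psi$ is birational to
the plane or, only if $p\ne2$, to a component of $z^2=f$. In the second
case, remove square factors from $f$. The surface is then rational, or it
is birational to the double plane branched along a reduced curve of degree
two, four or six. In degrees two and four, it is uniruled by Lemma
\ref{lem:weighted}. In degree six, it is normal and has trivial dualizing
sheaf. If its singularities are rational double points, its minimal
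resolution is a K3 surface. If not, the anticanonical divisor of the
minimal resolution is effective and nonzero, so the surface has Kodaira
dimension $-\infty$ and is ruled. The Tate conjecture holds for K3 surfaces
over finitely generated fields of characteristic different from two
\cite{Andre,MP}. Hence Proposition \ref{prop:twist} applies.
\end{proof}

\begin{remark}\label{rem:sharp}
Work over $\C$, and suppose that the curve $f=0$ is smooth of degree $d$
and transverse to the line at infinity. The holomorphic two-forms on
$z^m=f$ are spanned by the forms $P(x,y)\,dx\wedge dy/z^j$ with $0<j<m$ and
$\deg P<jd/m-2$. If
\[
2/d<j/m<1-2/d,
\]
then the corresponding character and its inverse both occur in
$H^{2,0}(X)$. For any curve $C$ in whose first cohomology this character
occurs, $X\times C$ then carries an invariant holomorphic three-form, and
the quotient is not uniruled. The pairs $(d,m)$ in the theorem of the
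introduction are exactly those for which no such $j$ exists, or for which
the only one is $j=m/2$ and the double plane is a K3 surface. For the
remaining pairs, the method of this paper does not prove the Tate
conjecture.
\end{remark}

\end{document}
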